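\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{mainth}{Main Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{Yelemma}{Ye's Lemma}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\newtheorem*{claim3}{Claim 3}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title{A quantitative Branner-Hubbard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using hyperbolic area, we bound the size of an arbitrary
Branner-Hubbard puzzle piece in terms of its combinatorics, with
constants depending only on the degree of the polynomial. The bound
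implies the theorem of Qiu-Yin and Kozlovski-van Strien on Cantor
Julia sets. For polynomials of bounded type we prove that all
pieces of depth $n$ have diameter $O(n^{-\alpha})$. Examples in
every degree $d\geqslant4$ show that a power of $n$ is the best
possible rate.
\end{abstract}

\section{Introduction}

\noindent Let $f$ be a complex polynomial of degree $d\geqslant2$
with filled-in Julia set $K_f$. We write $K_f(x)$ for the component
of $K_f$ through $x$. A component is \emph{critical} if it contains
a critical point, and \emph{wandering} if none of its forward
images is periodic.

Branner and Hubbard \cite{BH} characterized the cubic polynomials
with Cantor Julia set, and conjectured that their criterion holds
in all degrees. This was confirmed by Qiu and Yin and by Kozlovski
and van Strien.

\begin{theoremA}[\cite{QY} and \cite{KS}]
The Julia set of a polynomial $f$ is a Cantor set if and only if no
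critical component of $K_f$ is periodic. Every wandering component
of $K_f$ is a point.
\end{theoremA}

Both proofs rest on the enhanced nest of \cite{KSS} and the
Covering Lemma of \cite{KL1}. The theorem was extended to a class
of rational maps by Zhai \cite{Zh}. Recently Zeng \cite{Ze} proved
that every wandering exposed Julia component of a rational map is a
point. These statements say that puzzle pieces shrink, but not how
fast. Lower bounds for moduli are known along special nests: the
principal nest of a unicritical polynomial \cite{KL2}, and the
enhanced nest of a persistently recurrent critical point
\cite{KS,CDKS}. Our aim is an estimate for every piece of every
polynomial.

Let $G$ be the Green function of $f$, so that $G\circ f=dG$, and
let $G_{\max}$ be its largest value at a critical point of $f$. Fix
$r_0\in[G_{\max}+1,G_{\max}+2]$ outside the set
$$\Sigma=\{d^jG(c)\,|\,\,j\in\mathbb Z,\ f'(c)=0\}.$$
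The \emph{pieces} of depth $n\geqslant0$ are the components of
$\{G<r_0d^{-n}\}$. There is one piece $P_0$ of depth $0$. For $x\in
K_f$, let $P_n(x)$ be the piece of depth $n$ containing $x$. Then
$K_f(x)=\bigcap_nP_n(x)$. Put
$$D_n(x)=\deg(f^n|_{P_n(x)}).$$
The original estimate of \cite{BH} bounds
$\md(P_0-\overline{P_n(x)})$ from below by a multiple of
$\sum_{k<n}1/D_k(x)$. When this series converges it says nothing
about shrinking. We count the following events instead.

\begin{definition}\label{step}
Fix an integer $M\geqslant1$. A pair of depths $u<a$ is an
\emph{$M$-step} of $x$ if there is an integer $t\in[0,u]$ with
$2u-t<a$ such that
\begin{enumerate}
\item[(S1)] $\deg(f^t|_{P_u(x)})\leqslant M$;
\item[(S2)] no point lies in more than $M$ of the pieces
$f^i(P_a(x))$, $t\leqslant i\leqslant 2u-t$.
\end{enumerate}
The \emph{height} $h_n(x)$ is the largest $k$ for which there are
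depths $0\leqslant n_0<\cdots<n_k\leqslant n$ such that every
$(n_{i-1},n_i)$ is an $M$-step of $x$.
\end{definition}

There are two basic examples. If $D_u(x)\leqslant M$, then
$(u,u+1)$ is an $M$-step, with $t=u$. If $a>2u$ and the pieces
$f^i(P_a(x))$, $0\leqslant i\leqslant2u$, are pairwise disjoint,
then $(u,a)$ is a $1$-step, with $t=0$. In the second example
$D_u(x)$ may be arbitrarily large.

\begin{mainth}
(1)\; There are constants $C>0$ and $\theta\in(0,1)$, depending
only on $d$ and $M$, such that for every polynomial $f$ of degree
$d$, every $x\in K_f$ and every $n\geqslant1$,
\begin{align*}
\area P_n(x)&\leqslant C\,\theta^{2h_n(x)}\,(\diam P_0)^2,\\
\diam P_{n+1}(x)&\leqslant C\,\theta^{h_n(x)}\,
\log\big(2\min\{D_n(x),\,r_0n\}\big)\,\diam P_0 .
\end{align*}

(2)\; Let $M=2^{d-1}$. If $K_f(x)$ is wandering, then
$h_n(x)\to\infty$, and $\log D_n(x)\leqslant10d\,h_n(x)$ for
infinitely many $n$.
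\end{mainth}

Theorem A follows at once, see section 5. Part (1) makes no
assumption on the critical orbits, and it is uniform as $f$
approaches the connectedness locus. For example, suppose that the
first $\delta n$ images of $P_n(x)$ are pairwise disjoint for all
large $n$. Then $h_n(x)$ grows at least like $\log n$, so $\diam
P_n(x)=O(n^{-\alpha})$ with $\alpha=\alpha(d,\delta)>0$.

We also introduce polynomials of bounded type, whose critical
pieces of depth $n$ need a time proportional to $n$ to return. For
these we prove that $\md(P_n(x)-\overline{P_{32n}(x)})$ is bounded
below for all $x$ and $n$, so that the whole puzzle shrinks at a
power rate (Theorem \ref{bt}). For every $d\geqslant4$, neither
this rate nor the exponential dependence on $h_n(x)$ in the Main
Theorem can be improved, except for the constants (Theorem
\ref{sharp}). We have not been able to decide whether the
logarithmic factor in the diameter bound can always be omitted.

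The main tool is the hyperbolic area method, introduced by Ye
\cite{Ye} for wandering domains. Drach \cite{Dr} combined it with a
length-area argument to reprove the Covering Lemma, and our Lemma
\ref{hyp}(2) is an argument of the same kind. The area bound in
\cite{Dr} involves the degree of the covering. The new point here
is that, by averaging along the orbit, one can bound the area of
the inner piece of a step in the outer one independently of
$D_u(x)$. The enhanced nest and the Covering Lemma are not used.

Section 2 contains preliminary lemmas and the statement of the Main
Proposition. In section 3 we deduce part (1) of the Main Theorem
from that proposition, which is proved in section 4. Section 5
treats wandering components, and section 6 treats polynomials of
bounded type.

\section{Definitions and preliminary results}

\noindent Pieces are Jordan disks, and any two are nested or
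disjoint. The map $f$ sends a piece of depth $n\geqslant1$ properly
onto a piece of depth $n-1$. If $(u,a)$ is an $M$-step of $x$, so
is $(u,a')$ for every $a'>a$. We say that $x$ \emph{visits} a set
at time $i\geqslant0$ if $x_i=f^i(x)$ belongs to it. Put
$\kappa=2^{d-1}$.

\begin{lemma}\label{deg}
(1)\; Let $Q$ be a component of $f^{-j}(V)$, where $V$ is a
topological disk. If each critical point lies in at most $M$ of the
sets $f^i(Q)$, $0\leqslant i<j$, then
$\deg(f^j|_Q)\leqslant\kappa^M$.

(2)\; Suppose that $x\in K_f$ first visits a piece $Q$ of depth $s$
at time $t$. Then the pieces $f^i(P_{s+t}(x))$, $0\leqslant
i\leqslant t$, are pairwise disjoint, and
$\deg(f^t|_{P_{s+t}(x)})\leqslant\kappa$.

(3)\; Let $g:U\to V$ be a proper holomorphic map between
topological disks. If a disk $B\subset V$ contains all critical
values of $g$, then $g^{-1}(B)$ is connected.
\end{lemma}

\begin{proof}
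A proper map between disks with $m$ critical points, counted with
multiplicity, has degree $m+1\leqslant2^m$. This gives (1) and (3).
In (2), if the $i$-th and $j$-th pieces met for some $i<j\leqslant
t$, the former would lie in the latter. Then $x$ would visit $Q$ at
the earlier time $t-(j-i)$.
\end{proof}

Hyperbolic metrics have curvature $-1$. For a hyperbolic domain
$P$, we denote the density, area measure and diameter in its metric
by $\lambda_P$, $\area_P$ and $\diam_P$. Without a subscript, area
and diameter are Euclidean. We shall use the following consequence
of the Gauss-Bonnet formula.

\begin{Yelemma}[{\cite[Lemma 2.3]{Ye}}]
If $Z$ is a finite subset of a hyperbolic plane domain $X$, then
$\area_{X-Z}-\area_X$ is a nonnegative measure of total mass at
most $2\pi\#Z$.
\end{Yelemma}

For disks $R\subset\subset P$, the \emph{width} is
$W(P,R)=1/\md(P-\overline R)$. It is the infimum of the Dirichlet
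integrals of locally Lipschitz functions that equal $1$ on $R$ and
vanish on $\partial P$. It is also the extremal length of the
Jordan curves in $P-\overline R$ surrounding $R$, see \cite{Ah}.
The width decreases when $P$ is enlarged or $R$ is shrunk.

\begin{lemma}\label{hyp}
Let $Q\subset P$ be Jordan disks with $\area_P(Q)\leqslant A$.

(1)\; There is $\theta=\theta(A)\in[1/2,1)$ such that
$\lambda_P\leqslant\theta\lambda_Q$ on $Q$.

(2)\; For every Jordan disk $R\subset\subset Q$,
$$\diam_PR\leqslant\sqrt{A\,W(Q,R)},\qquad
W(P,R)\leqslant18\Big(1+2\sqrt{A\,W(Q,R)}\Big).$$
\end{lemma}

\begin{proof}
(1)\; This is the contraction property of Bloch subdomains, compare
\cite{BCMN}. Normalize so that $P=\mathbb D$ and the given point of
$Q$ is $0$. By the area bound, $Q$ omits a point $p\in\mathbb D$
for which $s=\log(1/|p|)$ is bounded below by a positive constant
depending on $A$. Now
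$\lambda_Q(0)\geqslant\lambda_{\mathbb D-\{p\}}(0)
=\lambda_{\mathbb D}(0)\sinh(s)/s$.

(2)\; By the definition of extremal length, some Jordan curve
$\gamma\subset Q$ surrounding $R$ has length
$\ell\leqslant2\sqrt{A\,W(Q,R)}$ in the metric of $P$. The closed
disk $\Gamma$ bounded by $\gamma$ lies in the convex hull of
$\gamma$, so $\diam_PR\leqslant\ell/2$. The Dirichlet integral of
$\max\{0,1-\dist_P(\cdot,\Gamma)\}$ is at most the area of the
$1$-neighborhood of $\gamma$. This neighborhood is covered by at
most $\ell+1$ balls of radius $2$, each of area $2\pi(\cosh2-1)<18$.
\end{proof}

Lemma \ref{hyp} will be applied to steps by means of the following
proposition.

\begin{mainprop}
There is a constant $A=A(d,M)$ such that
$$\area_{P_u(x)}(P_a(x))\leqslant A$$
whenever $(u,a)$ is an $M$-step of $x$.
\end{mainprop}

\section{Widths of puzzle pieces}

\noindent Each application of Lemma \ref{hyp}(2) replaces a width
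by its square root. So a crude bound at the bottom of a nest will
be enough. We give two such bounds.

The annulus $\{r_0-1/2<G<r_0\}$ has modulus $1/(4\pi)$ and
surrounds $f^{-1}(P_0)$. The function
$\varphi_0=\min\{1,2(r_0-G)\}$ on $P_0$ equals $1$ on $f^{-1}(P_0)$
and has Dirichlet integral $4\pi$. Composing it with $f^n$ gives
\begin{equation}\label{rough}
W(P_n(x),P_{n+1}(x))\leqslant4\pi D_n(x).
\end{equation}
The right side may be exponential in $n$. The second bound is
polynomial. For $m\geqslant0$, let
$$Z_m=\{f^i(c)\,|\,\,f'(c)=0,\ 1\leqslant i\leqslant m\}\cap P_0 .$$
This set has at most $dm$ points and contains the critical values
of $f^m$ in $P_0$.

\begin{lemma}\label{poly}
If $u<a$ and $\deg(f^u|_{P_a(x)})\leqslant E$, then
$$W(P_u(x),P_{a+1}(x))\leqslant C(d)\,E\,r_0\,a^2 .$$
\end{lemma}

\begin{proof}
Put $s=a-u$ and $\eta=(\log d)/(2d)$. The interval
$(r_0d^{-s-1},r_0d^{-s})$ contains at most $d-1$ points of
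$\Sigma$, so it contains an interval $[r,e^\eta r]$ disjoint from
$\Sigma$. Let $B$ be the component of $\{G<r\}$ with
$$f^u(P_{a+1}(x))\subset B\subset f^u(P_a(x)).$$
The positive critical values of $G$ and the positive values of $G$
on $Z_u$ belong to $\Sigma$. An \emph{ascending line} is a path
that follows the gradient of $G$ up to $\partial P_0$, continuing
along any ascending branch when it hits a critical point of $G$.

We first separate each $z\in Z_u-B$ from $B$. We shall find a union
$\gamma_z\subset\{G\geqslant e^\eta r\}$ of at most two ascending
lines such that $z$ is not in the component of $P_0-\gamma_z$
containing $B$. If $G(z)\geqslant r$, then $G(z)>e^\eta r$, and we
take an ascending line from $z$.

Otherwise $z$ lies in another component of $\{G<r\}$. Let $\rho$ be
the largest number such that $z$ and $B$ lie in different
components of $\{G<\rho\}$. They lie in a single component $T$ of
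$\{G\leqslant\rho\}$. So $\rho$ is a critical value of $G$, and
$e^\eta r<\rho\leqslant G_{\max}$. By the maximum principle, $T$ is
a finite union of closed Jordan disks, joined without cycles at
critical points of $G$. One of these points, $\zeta$, separates $z$
from $B$ in $T$. Around $\zeta$ the sectors of $\{G<\rho\}$
alternate with those of $\{G>\rho\}$, and exactly one of the former
leads to $B$ in $T-\{\zeta\}$. Let $\gamma_z$ consist of two
ascending lines from $\zeta$, one on each side of this sector. It
separates this sector in $P_0$ from the other sectors of
$\{G<\rho\}$, and meets $T$ only at $\zeta$. Hence it separates $z$
from $B$.

Let $\Gamma=\bigcup_z\gamma_z$, and let $\Omega$ be the component
of $P_0-\Gamma$ containing $B$. Then $\Omega$ is simply connected
and $\Omega\cap Z_u\subset B$. Let $\Omega'\subset P_u(x)$ be the
component of $f^{-u}(\Omega)$ containing $x$. By Lemma
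\ref{deg}(3), $\Omega'\cap f^{-u}(B)$ is connected, so it lies in
$P_a(x)$. Therefore $\deg(f^u|_{\Omega'})\leqslant E$.

It remains to construct a test function on $\Omega$. On $\{G>0\}$
consider the metric $\sigma=|\nabla G||dz|/G$, whose lengths are
preserved by $f$. Each $\gamma_z$ has length at most $2(s+1)\log
d$. Put $\varepsilon=\eta/(dr_0)$.

Every $\sigma$-ball of radius $2\varepsilon$ centered at a point
$y\in\Gamma$ has area at most $C(d)\varepsilon^2$. To see this,
choose $j\geqslant0$ with $r_0\leqslant G(f^j(y))<dr_0$. In the
logarithm $w$ of the B\"ottcher coordinate,
$\sigma=|dw|/\mathrm{Re}\,w$ on the cylinder
$\{\mathrm{Re}\,w>G_{\max}\}/2\pi i\mathbb Z$. By the choice of
$\varepsilon$, the ball of radius $2\varepsilon$ about $f^j(y)$ is
an embedded hyperbolic disk in this cylinder. Its pull-backs along
the orbit of $y$ are pairwise disjoint, because
$4\varepsilon<\log d$ and so $G$ takes disjoint sets of values on
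them. By Lemma \ref{deg}(1), the pull-back at $y$ covers it at most
$\kappa$ times. This pull-back contains the ball about $y$, which
proves the area bound.

Now put
$\psi=\min\{\varphi_0,\dist_\sigma(\cdot,\Gamma)/\varepsilon\}$ on
$\Omega$, the distance being infinite on $K_f$. Then $\psi=0$ on
$\partial\Omega$, and $\psi=1$ on $B$ since
$\varepsilon\leqslant\eta$. The $\varepsilon$-neighborhood of
$\Gamma$ is covered by at most $C(d)us/\varepsilon$ of the balls
above. So the Dirichlet integral of $\psi$ is at most
$4\pi+C(d)us/\varepsilon\leqslant C(d)r_0a^2$. The function
$\psi\circ f^u$ on $\Omega'$, extended by zero, gives the lemma.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
Let $A$ be given by the Main Proposition and $\theta=\theta(A)$ by
Lemma \ref{hyp}. Let $k=h_n(x)$, take $n_0<\cdots<n_k\leqslant n$
as in Definition \ref{step}, and put $U_i=P_{n_i}(x)$. We may
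assume $k\geqslant1$. Lemma \ref{hyp}(1) and the Schwarz lemma give
\begin{equation}\label{contr}
\frac{2}{\diam P_0}\leqslant\lambda_{P_0}\leqslant
\theta^i\lambda_{U_i}\quad\text{on }U_i .
\end{equation}
Since $P_n(x)\subset U_k$ and $\area_{U_{k-1}}(U_k)\leqslant A$,
the case $i=k-1$ proves the area bound.

Put $R=P_{n+1}(x)$, $W_i=W(U_i,R)$ and
$\Lambda=2\min\{D_n(x),r_0n\}\geqslant2$. By (S1), (S2) and Lemma
\ref{deg}(1), the degree of $f^{n_{k-1}}$ on $U_k$ is at most
$M\kappa^M$. So (\ref{rough}) and Lemma \ref{poly} give
$$W_{k-1}\leqslant H\Lambda^2$$
for a constant $H=H(d,M)$. We take $H\geqslant18^2(1+2\sqrt A)^2$.
By Lemma \ref{hyp}(2), if $W_i\leqslant Hy$ with $y\geqslant1$,
then $W_{i-1}\leqslant H\sqrt y$. Hence
$$W_{k-1-j}\leqslant H\Lambda^{2^{1-j}}
\qquad(0\leqslant j\leqslant k-1).$$
Let $j\geqslant1$ be the least integer with
$2^{j-1}\geqslant\log_2\Lambda$. Then
$$\theta^{-j-2}\leqslant2^{j+2}\leqslant16\log_2\Lambda .$$
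If $k<j+2$, then $16\,\theta^k\log_2\Lambda\geqslant1$ and the
diameter bound is trivial. Otherwise $W_{k-1-j}\leqslant2H$, and by
Lemma \ref{hyp}(2) the diameter of $R$ in the metric of $U_{k-2-j}$
is at most $\sqrt{2AH}$. Now (\ref{contr}) yields
$$\diam R\leqslant\tfrac12\sqrt{2AH}\,\theta^{k-2-j}\diam P_0
\leqslant8\sqrt{2AH}\,\theta^k\log_2\Lambda\,\diam P_0 .\qedhere$$
\end{proof}

\section{Proof of the Main Proposition}

\noindent Let $t$ be as in Definition \ref{step} and put $m=u-t$.
Write
$$P'=f^t(P_u(x)),\qquad Q'=f^t(P_a(x)),\qquad
Q_i=f^{u+i}(P_a(x))\quad(0\leqslant i\leqslant m).$$
The piece $P'$ has depth $m$. All the $Q_i$ have positive depth, so
they lie in $f^{-1}(P_0)$. By (S2) and Lemma \ref{deg}(1), $f^{2m}$
has degree at most $E=\kappa^M$ on $Q'$.

The map $f^t:P_u(x)\to P'$ has degree at most $M$, hence fewer than
$M$ critical values. After removing them and their preimages it is
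a covering, and so a local hyperbolic isometry. The Schwarz lemma
and Ye's Lemma give
\begin{equation}\label{a1}
\area_{P_u(x)}(P_a(x))\leqslant M\big(\area_{P'}(Q')+2\pi M\big).
\end{equation}
Let $X_j=P_0-Z_j$, and let $\mu_j=\area_{X_j}$. Since $f^m:P'\to
P_0$ is a covering over $X_m$, we have in the same way
\begin{equation}\label{a2}
\area_{P'}(Q')\leqslant E\,\mu_m(Q_0).
\end{equation}

The total $\mu_m$-area of $f^{-1}(P_0)$ may be of order $m$. We
show that $Q_0$ can carry only a bounded part of it. By Ye's Lemma,
$\nu=\mu_{m+1}-\mu_m$ is a nonnegative measure of mass at most
$2\pi d$. The map $f:f^{-1}(X_{m+1})\to X_{m+1}$ is a covering, and
$f^{-1}(X_{m+1})\subset X_m$. Hence for $0\leqslant i<m$,
$$\mu_m(Q_i)\leqslant\deg(f|_{Q_i})\,\mu_{m+1}(Q_{i+1})
=\deg(f|_{Q_i})\big(\mu_m(Q_{i+1})+\nu(Q_{i+1})\big).$$
Iterating this inequality and using (S2), we obtain for every
$0\leqslant j\leqslant m$
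\begin{equation}\label{a3}
\mu_m(Q_0)\leqslant E\Big(\mu_m(Q_j)+\sum_{i=1}^j\nu(Q_i)\Big)
\leqslant E\big(\mu_m(Q_j)+2\pi dM\big).
\end{equation}

The set $f^{-1}(P_0)$ is surrounded in $P_0$ by an annulus of
modulus $1/(4\pi)$. By Gr\"otzsch's theorem its hyperbolic diameter
in $P_0$ is bounded, so $\mu_0(f^{-1}(P_0))$ is at most an absolute
constant $A_0$. Using (S2) and Ye's Lemma again,
$$\sum_{j=0}^m\mu_m(Q_j)\leqslant M\,\mu_m(f^{-1}(P_0))
\leqslant M(A_0+2\pi dm).$$
The sum has $m+1$ terms, so $\mu_m(Q_j)\leqslant M(A_0+2\pi d)$ for
some $j$. Inserting this in (\ref{a3}), (\ref{a2}) and (\ref{a1})
gives the proposition with
$$A=M^2\big(E^2(A_0+4\pi d)+2\pi\big).$$
\qed

\section{Wandering components}

\begin{proof}[Proof of part (2) of the Main Theorem]
Let $K_f(x)$ be wandering and $M=\kappa$. For each $u$, the pieces
$f^i(P_a(x))$, $0\leqslant i\leqslant2u$, are pairwise disjoint
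once $a$ is large. Hence $h_n(x)\to\infty$. This finishes the proof
if $D_n(x)$ has a bounded subsequence. So we assume
$D_n(x)\to\infty$.

For a piece $Q$ of depth $s$, write $D(Q)=\deg(f^s|_Q)$. Let
$Y\subset K_f$ be the $\omega$-limit set of $x$. A piece meets $Y$
if and only if $x$ visits it infinitely often.

\begin{claim1}
Every $y\in Y$ visits every piece meeting $Y$ infinitely often.
\end{claim1}

Let $Q$ be such a piece, and suppose that the gaps between the
visits of $x$ to $Q$ are unbounded. By Lemma \ref{deg}(2), $x$
visits pieces $Q^*$ of arbitrarily large depth with
$D(Q^*)\leqslant\kappa D(Q)$. The first visit of $x$ to such a
piece gives a depth $n$, at least that of $Q^*$, with
$D_n(x)\leqslant\kappa^2D(Q)$. This contradicts $D_n(x)\to\infty$.
So all $x_i$ visit $Q$ within a bounded time. Since $Q\cap K_f$ is
closed, the same holds for all points of $Y$. The claim follows
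because $f(Y)\subset Y$.

\medskip
Let $N(s)$ be the number of pieces of depth $s$ meeting $Y$. Choose
$s_0\geqslant1$ so large that, in any piece of depth at least $s_0$
which meets $Y$, the critical points (if any) lie in a single
component of $K_f$, and this component meets $Y$. The next claim is
a puzzle version of the Morse-Hedlund theorem on aperiodic words
\cite[Chapter 1]{Lo}.

\begin{claim2}
$N(s+1)>N(s)$ for all $s\geqslant s_0$.
\end{claim2}

Suppose instead that $N(s+1)=N(s)$. Let $Q$ be a piece of depth
$s+1$ meeting $Y$. Then $f(Q)$ contains exactly one piece $R$ of
depth $s+1$ meeting $Y$. By the choice of $s_0$, $R$ contains all
critical values of $f|_Q$. By Lemma \ref{deg}(3), $Q\cap f^{-1}(R)$
is a single piece, and it contains $Q\cap Y$. Thus $N(s+2)=N(s+1)$.
By induction, $N$ is constant from $s$ on, and the same description
holds for pieces $Q$ of every depth $n\geqslant s+1$ that meet $Y$.
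In particular, only finitely many components of $K_f$ meet $Y$.

Choose $i_0$ so that $P_{s+1}(x_i)$ meets $Y$ for all $i\geqslant
i_0$. Suppose that $n\geqslant s+1$ and $P_n(x_i)$ meets $Y$ for
all $i\geqslant i_0$. For $Q=P_n(x_i)$ we then have
$R=P_n(x_{i+1})$. So $P_{n+1}(x_i)=Q\cap f^{-1}(R)$ meets $Y$. By
induction on $n$, the component $K_f(x_i)$ meets $Y$ for every
$i\geqslant i_0$. This is impossible for a wandering component, and
Claim 2 is proved.

\begin{claim3}
There are nested pieces $Q_1\supset Q_2\supset\cdots$ meeting $Y$,
of depths $s_1<s_2<\cdots$, such that
$D(Q_{k+1})\leqslant\kappa^2D(Q_k)$, $s_{k+5}>2s_k$, and the pieces
$f^i(Q_{k+5})$, $0\leqslant i\leqslant2s_k$, are pairwise disjoint.
\end{claim3}

Fix $y\in Y$, and put $s_1=2s_0$ and $Q_k=P_{s_k}(y)$. Suppose that
$s_k$ is defined. By Claim 1, $y$ visits all $N(s_k)$ pieces of
depth $s_k$ that meet $Y$. Let $\tau_k$ be the latest of the first
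visiting times. By Claim 2,
$$\tau_k\geqslant N(s_k)-1\geqslant s_k-s_0\geqslant s_k/2 .$$
Let $t\geqslant\tau_k$ be the first time with $f^t(y)\in Q_k$, and
put $s_{k+1}=s_k+t\geqslant3s_k/2$. Apply Lemma \ref{deg}(2) on
each of the time intervals $[0,\tau_k]$ and $[\tau_k,t]$. It gives
$D(Q_{k+1})\leqslant\kappa^2D(Q_k)$, and it shows that the pieces
$f^i(Q_{k+1})$, $0\leqslant i\leqslant\tau_k$, are pairwise
disjoint. Since
$s_{k+5}>\tau_{k+4}\geqslant\frac12(\frac32)^4s_k>2s_k$, Claim 3
follows.

\medskip
Now let $t_k$ be the time of the first visit of $x$ to $Q_k$, and
put $n_k=t_k+s_k$. The sequence $t_k$ is nondecreasing. We check
that $(n_k,n_{k+5})$ is a $\kappa$-step of $x$, with $t=t_k$. We
have $2n_k-t_k=t_k+2s_k<n_{k+5}$, and (S1) holds by Lemma
\ref{deg}(2). Consider the pieces $f^i(P_{n_{k+5}}(x))$ with
$t_k\leqslant i\leqslant t_k+2s_k$. Those with $i\leqslant t_{k+5}$
are pairwise disjoint by Lemma \ref{deg}(2), and the others are
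pairwise disjoint by Claim 3. So no point lies in more than two of
them, and (S2) holds.

For $n=n_{5j+1}$ we conclude that $h_n(x)\geqslant j$ and
$D_n(x)\leqslant\kappa^{10j+1}D(Q_1)$. Thus $\log
D_n(x)\leqslant10d\,h_n(x)$ for all large $j$.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $K_f(x)$ is wandering, the two parts of the Main Theorem show
that $\diam P_n(x)\to0$. Suppose that $K_f(x)$ is eventually mapped
to a cycle of components containing no critical point. Then all
sufficiently deep pieces around this cycle are free of critical
points, so $D_n(x)$ is bounded. With $M=\sup_nD_n(x)$ we have
$h_n(x)=n$, and again $\diam P_n(x)\to0$. Hence, if no critical
component is periodic, $K_f$ is totally disconnected and the Julia
set is a Cantor set. Conversely, a periodic critical component is
the filled-in Julia set of a polynomial-like map of degree at least
two, so it is not a point; see \cite{BH}.
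\end{proof}

\section{Polynomials of bounded type}

\begin{definition}
Let $L\geqslant2$ be an integer. A polynomial $f$ is \emph{of type
$L$} if every piece $Q$ of depth $n$ containing a critical point is
disjoint from $f^p(Q)$ for $1\leqslant p<n/L$. It is \emph{of
bounded type} if it is of type $L$ for some $L$.
\end{definition}

This is a quantitative form of the hypothesis that no critical
component is periodic. It allows any number of recurrent critical
points.

\begin{theorem}\label{bt}
There are positive constants $\varepsilon$, $\alpha$ and $C$,
depending only on $d$ and $L$, such that for every polynomial $f$
of degree $d$ and type $L$, every $x\in K_f$ and every
$n\geqslant1$,
$$\md(P_n(x)-\overline{P_{32n}(x)})\geqslant\varepsilon,\qquad
\diam P_n(x)\leqslant Cn^{-\alpha}\diam P_0 .$$
\end{theorem}

We begin with a degree bound. If $f^i(P_n(x))$ and $f^j(P_n(x))$
contain the same critical point and $i<j$, then
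$j-i\geqslant(n-i)/L$, that is, $n-j\leqslant(1-1/L)(n-i)$. So a
given critical point lies in at most $1+L\log(n/s)$ of the pieces
$f^i(P_n(x))$, $0\leqslant i\leqslant n-s$. By Lemma \ref{deg}(1),
\begin{equation}\label{count}
\deg(f^{n-s}|_{P_n(x)})\leqslant\kappa^{1+L\log(n/s)}
\qquad(1\leqslant s\leqslant n).
\end{equation}

\begin{lemma}\label{btstep}
There is $M=M(d,L)$ such that, for all $x\in K_f$ and
$n\geqslant1$, either $(n,16n)$ or $(4n,16n)$ is an $M$-step of
$x$.
\end{lemma}

\begin{proof}
Put $Q_i=f^i(P_{16n}(x))$. If $Q_0,\ldots,Q_{2n}$ are pairwise
disjoint, then $(n,16n)$ is a $1$-step. Otherwise $Q_i\subset
Q_{i+p}$ for some $i\geqslant0$ and $p\geqslant1$ with
$i+p\leqslant2n$. It follows that
\begin{equation}\label{per}
P_s(x_j)=P_s(x_{j+p})\quad\text{whenever }j\geqslant i
\text{ and }j+p+s\leqslant16n .
\end{equation}
Let $q\leqslant p$ be the least positive integer such that
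$Q_{i'}\subset Q_{i'+q}$ for some $i'$ with $i'+q\leqslant8n$. Then
(\ref{per}) also holds with $(i',q)$ in place of $(i,p)$.

Put $u=4n$. Suppose that $i\leqslant j<u$ and that
$f^j(P_u(x))=P_s(x_j)$ contains a critical point, where $s=u-j$.
Choose $j'\in[8n,10n)$ congruent to $j$ modulo $p$. The two
periodicities give
$$P_s(x_j)=P_s(x_{j'})=P_s(x_{j'+q}).$$
So this critical piece meets its image under $f^q$, and therefore
$s\leqslant Lq$.

Let $t=\max\{0,u-Lq\}$. We have just shown that if $j<t$ and
$f^j(P_u(x))$ contains a critical point, then $j<i\leqslant2n$. By
(\ref{count}), $\deg(f^t|_{P_u(x)})\leqslant\kappa^{1+L}$. The
interval $[t,2u-t]$ lies in $[0,8n]$ and has length at most $2Lq$.
By the minimality of $q$, no point lies in more than $2L+1$ of the
pieces $Q_j$ with $j$ in this interval. Thus $(4n,16n)$ is an
$M$-step with $M=\max\{\kappa^{1+L},2L+1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bt}]
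Let $\omega_n=\max_{x\in K_f}W(P_n(x),P_{32n}(x))$. By
(\ref{rough}), $\omega_1\leqslant4\pi d$. Let $n\geqslant2$ and
$n'=\lfloor n/2\rfloor$. Lemma \ref{btstep}, the Main Proposition
and Lemma \ref{hyp}(2) give
$$W(P_n(x),P_{32n}(x))\leqslant
18\Big(1+2\sqrt{A\,W(P_{16n}(x),P_{32n}(x))}\Big).$$
Put $y=f^{16n-n'}(x)$. The map $f^{16n-n'}$ sends $P_{16n}(x)$ onto
$P_{n'}(y)$, with degree bounded in terms of $d$ and $L$ by
(\ref{count}). It sends $P_{32n}(x)$ into $P_{32n'}(y)$. Pulling
back test functions, we obtain
$$\omega_n\leqslant C(d,L)\big(1+\sqrt{\omega_{n'}}\,\big).$$
Hence $\omega_n\leqslant1/\varepsilon$ for all $n$, for some
$\varepsilon=\varepsilon(d,L)>0$. By Gr\"otzsch's inequality,
$\md(P_0-\overline{P_n(x)})\geqslant
\varepsilon\lfloor\log_{32}n\rfloor$. The diameter bound follows
with $\alpha=2\pi\varepsilon/\log32$.
\end{proof}

Finally we show that the rates are of the right form. The examples
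have Fibonacci combinatorics. For real maps with a critical point
of high order, such combinatorics is known to produce bounded
geometry, see \cite{BKNS} and \cite{Sm}. We give a direct proof of
what we need.

\begin{theorem}\label{sharp}
For every $d\geqslant4$ there is a polynomial $f$ of degree $d$ and
of bounded type, with $0\in K_f$, such that for some constants
$c,\beta>0$ and $\vartheta\in(0,1)$,
$$\diam P_n(0)\geqslant cn^{-\beta},\qquad
\diam P_{n+1}(0)\geqslant c\,\vartheta^{h_n(0)}$$
for all $n\geqslant1$ and every choice of $M$.
\end{theorem}

\begin{proof}
Let $e_0e_1e_2\ldots=01001010\ldots$ be the Fibonacci word, and let
$F_1=1$, $F_2=2$, $F_{k+2}=F_{k+1}+F_k$. We use two classical
facts: the prefix of length $F_{k+2}-2$ has period $F_k$
\cite[Chapter 2]{Lo}, and the word contains no fourth power
\cite{Ka}.

Let $V=\{|z|<2d\}$, and consider
$$f(z)=v+\lambda z^3\prod_{j=1}^{d-3}(z-j),\qquad v\in[-d,d].$$
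Fix a large $\lambda>0$. For all these $v$, the set $f^{-1}(V)$
consists of small disks $U_j\ni j$, $0\leqslant j\leqslant d-3$,
with disjoint closures. Its only critical point is $0$, and
$K_f=\bigcap_nf^{-n}(V)$. Each $U_j\cap\mathbb R$ is an interval
mapped homeomorphically onto $(-2d,2d)$. Let $g_j$ be the inverse
homeomorphism, which depends continuously on $v$. The map $v\mapsto
g_{e_1}\circ\cdots\circ g_{e_n}(0)$ sends $[-d,d]$ into itself, so
it has a fixed point. Let $v$ be an accumulation point of these
fixed points as $n\to\infty$. For this $v$ we have $f^i(0)\in
U_{e_i}$ for all $i\geqslant0$.

Choose $b\geqslant1$ with $f^{-b}(V)\subset P_0$ and
$f^{-b}(P_0)\subset V$. Two points of the orbit of $0$ whose
itineraries agree in the first $n+b$ places lie in a common
interval of $f^{-n-b}(V)$, hence in the same piece of depth $n$.
Conversely, if they lie in the same piece of depth $n+b$, their
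itineraries agree in the first $n$ places.

Suppose that $f^i(P_n(0))$ meets $f^j(P_n(0))$, where
$i<j\leqslant n$. Then the word $e_i\ldots e_{n-b-1}$ has period
$j-i$ or is shorter than $j-i$. Hence
\begin{equation}\label{four}
n-b-i<4(j-i).
\end{equation}
Pieces of depth greater than $b$ contain no critical point other
than $0$. So the case $i=0$ of (\ref{four}) shows that $f$ is of
type $b+4$. Also, (\ref{four}) gives $j>(n-b)/4$, so $(u,8u+b)$ is
a $1$-step of $0$ for every $u$. Hence $h_n(0)\geqslant c_1\log
n-c_2$ with $c_1>0$, for every $M$. It is therefore enough to prove
the first inequality of the theorem.

For large $k$, put $s_k=F_{k+1}-2-b$, $V_k=P_{s_k}(0)$,
$\delta_k=\diam V_k$ and $g=f^{F_k}$. The itineraries of $0$ and
$g(0)$ agree in the first $F_{k+1}-2$ places, so $g(0)\in V_k$.
Since $s_{k+1}-F_k=s_k$ and $s_k-F_k=s_{k-2}$,
$$g(V_{k+1})=V_k,\qquad g(V_k)=V_{k-2}.$$

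Let $s=\lfloor s_{k-2}/32\rfloor$, and let $V'$ be the component of
$P_s(0)\cap\{|z|<2\delta_{k-2}\}$ containing $V_{k-2}$. It is a
topological disk. Taking the minimum of two test functions and
using Theorem \ref{bt}, we get
$$W(V',V_{k-2})\leqslant1/\varepsilon+2\pi/\log2 .$$
The component $U'$ of $g^{-1}(V')$ containing $V_k$ lies in
$P_{F_k+s}(0)$, where $g$ has bounded degree by (\ref{count}). So
$\md(U'-\overline{V_k})$ is bounded below. By Teichm\"uller's
modulus theorem \cite{Ah}, $U'$ contains the disk
$\{|z|<\rho\delta_k\}$ for some $\rho>0$ independent of $k$.

The function $g-g(0)$ vanishes to order at least $3$ at $0$, and it
is bounded by $4\delta_{k-2}$ on this disk. If
$\delta_{k+1}<\rho\delta_k$, the Schwarz lemma and $g(V_{k+1})=V_k$
give
$$\delta_k\leqslant8\,\delta_{k-2}
\Big(\frac{\delta_{k+1}}{\rho\,\delta_k}\Big)^3 .$$
If $\delta_{k+1}\geqslant\rho\delta_k$, this inequality is trivial.
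In terms of $m_k=\log(\delta_k/\delta_{k+1})$ it reads
$$3m_k\leqslant m_{k-1}+m_{k-2}+\log(8/\rho^3).$$
Hence $m_k$ is bounded, and $\delta_k$ decreases at most
geometrically. Since $s_k$ increases geometrically, $\diam
P_n(0)\geqslant cn^{-\beta}$ for suitable $c,\beta>0$.
\end{proof}

\end{document}
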